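\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\D{\mathbb{D}}
\newcommand\Ss{\mathbb{S}}
\newcommand\Cal{\mathrm{Cal}}
\newcommand\Ru{\mathrm{Ru}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}

\title{The Calabi invariant and the simplicity of groups of conservative diffeomorphisms in finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r>1$ be a real number which is not an integer. We prove that the kernel of the Calabi invariant on the compactly supported area-preserving $C^r$ diffeomorphisms of the disk is a simple group. More generally, Thurston's simplicity theorem for volume-preserving diffeomorphisms of a closed manifold holds in class $C^r$. So does Banyaga's theorem for Hamiltonian diffeomorphisms of a closed $2n$-manifold, provided that $r>2n-1$. On the two-sphere, the threshold $r=1$ cannot be lowered.
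\end{abstract}

\tableofcontents

\section{Introduction}

We first recall the groups under study.

Let $M$ be a connected manifold of dimension $m\geq2$ without boundary. Let $\omega$ be a symplectic form or a volume form on $M$, and let $p\in\{2,m\}$ be its degree. A diffeomorphism or a vector field is \emph{conservative} if it preserves $\omega$. For $r=k+\alpha$, with $k\geq1$ an integer and $0<\alpha<1$, a map is of \emph{class $C^r$} if its derivatives of order $k$ are $\alpha$-H\"older.

A \emph{$C^r$ isotopy} is a path of conservative diffeomorphisms which starts at $\id$, is supported in a fixed compact set, is continuous in the $C^1$ topology and is bounded in the $C^r$ norm. Its \emph{flux} is the class in $H^{p-1}(M,\R)$ whose value on a cycle is the integral of $\omega$ over the chain swept out by that cycle. We denote by $G^r(M)$ the group of endpoints of $C^r$ isotopies with zero flux. Smooth isotopies define $G^\infty(M)$ in the same way. If $M$ is closed and symplectic, $G^\infty(M)$ is the group of Hamiltonian diffeomorphisms.

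For the open disk $\D$ and the sphere $\Ss^2$, the group $G^r$ consists of all compactly supported $C^r$ diffeomorphisms preserving the area form (Corollary \ref{all}). If $\vartheta$ is a primitive of $\omega$ on $\D$ and $f\in G^r(\D)$, then $f^*\vartheta-\vartheta$ has a unique compactly supported primitive. The integral of this primitive is the \emph{Calabi invariant} $\Cal(f)$. It defines a morphism onto $\R$.

In the smooth category there are no further invariants.

\begin{theorem}[Banyaga \cite{Ban78}, Thurston \cite{Thu}; see \cite{Ban97}]\label{smooth}
If $M$ is closed, the group $G^\infty(M)$ is simple. The kernel of $\Cal$ in $G^\infty(\D)$ is simple.
\end{theorem}

For homeomorphisms of surfaces the situation is very different. Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS} proved that the group of compactly supported area-preserving homeomorphisms of $\D$ is not simple. With Mak and Smith \cite{CGHMSS}, they showed that $\Cal$ has infinitely many extensions to this group. In finite regularity, Joly \cite{Joly} constructed and compared three extensions of $\Cal$ to the $C^1$ diffeomorphisms of the closed disk, and deduced that their group is not perfect. This leaves open whether the Calabi invariant is the only obstruction.

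\begin{question}\label{Q}
Does Theorem \ref{smooth} hold for diffeomorphisms of finite regularity?
\end{question}

Without the conservative condition, Mather \cite{Mat1,Mat2} proved simplicity in class $C^k$ for every integer $k\neq m+1$. Tsuboi \cite{Tsu} obtained an analogue for contact diffeomorphisms of low regularity. These proofs conjugate by dilations, which are not conservative. The proof of Theorem \ref{smooth} relies instead on Herman's theorem on Diophantine translations, which loses derivatives; Edtmair's quantitative refinement \cite{Edt1} is also a result in the smooth category. As far as we know, Question \ref{Q} had not been answered for any finite $r\geq1$, on any manifold.

We answer it positively in H\"older classes.

\begin{theorem}\label{disk}
Let $r>1$, $r\notin\Z$. The kernel of $\Cal:G^r(\D)\to\R$ is simple.
\end{theorem}

\begin{coro}\label{unique}
For such $r$, the nontrivial normal subgroups of $G^r(\D)$ are the preimages under $\Cal$ of the subgroups of $\R$, and $\Cal$ is the abelianization of $G^r(\D)$. In particular, the smooth Calabi morphism has exactly one extension to a morphism $G^r(\D)\to\R$, continuous or not.
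\end{coro}

The method works in every dimension.

\begin{theorem}\label{closed}
Let $M$ be closed and connected, and let $r\notin\Z$. The group $G^r(M)$ is simple in each of the following cases:
\begin{enumerate}
\item $\omega$ is a volume form and $r>1$;
\item $\omega$ is a symplectic form, $\dim M=2n$ and $r>2n-1$.
\end{enumerate}
In particular, for every $k\geq1$ and $0<\alpha<1$, the group of $C^{k+\alpha}$ diffeomorphisms of $\Ss^2$ preserving area and orientation is simple.
\end{theorem}

On the sphere, simplicity fails immediately below the exponent $1$.

\begin{prop}\label{sharp}
Consider the homeomorphisms of $\Ss^2$ which preserve area and orientation and which, together with their inverses, are $\alpha$-H\"older for every $\alpha<1$. They form a group which is not perfect.
\end{prop}

This proposition is a short application of \cite{CGHMSS}. It is close in spirit to Edtmair's domain with boundary just below $C^2$ for which packing stability fails \cite{Edt2}.

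Our results do not cover integer values of $r$, and in particular the class $C^1$ of \cite{Joly}. Nor do they cover $1<r\leq 2n-1$ on symplectic manifolds of dimension $2n\geq4$.

Let us describe the proof. From Mather we take the following principle: if every small diffeomorphism can be replaced continuously, modulo commutators, by a much smaller one, then a fixed point theorem gives perfectness. The new step is a conservative way of reducing the norm. No conservative linear map contracts all frequencies. However, in the plane, a hyperbolic map of norm $\lambda$ divides by about $\lambda$ the frequencies lying in a sector of angle $\lambda^{-2}$. We factor a diffeomorphism into a smooth map and about $\lambda^2$ pieces, each oscillating in one sector, and we conjugate each piece by a map adapted to its sector. This multiplies the $C^r$ norm of each piece by about $\lambda^{-r-1}$. The total factor is about $\lambda^{1-r}$, which is small when $r>1$. The smooth factor is handled by Theorem \ref{smooth}.

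To factor without losing derivatives, we use isotopies whose time is a frequency, a device that goes back to Nash \cite{Nash}. Decompositions into sectors are classical in harmonic analysis \cite[Chapter IX]{Stein}. The contraction of cones of frequencies by hyperbolic maps is familiar from the theory of transfer operators \cite{BT}.

\medskip
\noindent\textbf{Organization}

Section \ref{prelim} fixes the notation and the analytic tools. Section \ref{three} contains three constructions, which are combined in Section \ref{reduction} to reduce the norm. Section \ref{proofs} proves the simplicity theorems, and Section \ref{example} gives the example behind Proposition \ref{sharp}.

\section{Preliminaries}\label{prelim}

\noindent\textbf{Conventions.} Until Section \ref{example}, we fix $r=k+\alpha$ with $0<\alpha<1$ and
\begin{equation}\label{threshold}
r>m-p+1 .
\end{equation}
This is the hypothesis of Theorems \ref{disk} and \ref{closed}. We also fix $\beta\in(0,1)$ with $1+\beta<r$, and set $s=k+2+\beta$. The letter $C$ denotes constants depending only on these data. Constants which also depend on a parameter $\lambda$ are written $C_\lambda$.

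On $\R^m$, the form $\omega$ is the standard one and $B_\varrho$ is the open ball of radius $\varrho$ centered at $0$. A \emph{ball} in $M$ is the image of a round ball under a smooth embedding which preserves the forms. Every point lies in a ball, by the theorems of Darboux and Moser. Conjugation by a dilation of $\R^m$ preserves conservative maps, so statements about balls can be rescaled.

\medskip
\noindent\textbf{H\"older norms.} We write $\|\cdot\|_\sigma$ for the $C^\sigma$ norm. We use the interpolation inequalities between these norms and the following estimates; see the appendix of \cite{Hor}. First,
\begin{equation}\label{product}
\|uv\|_\sigma\leq C(\|u\|_\sigma\|v\|_0+\|u\|_0\|v\|_\sigma).
\end{equation}
Next, let $\psi$ be a diffeomorphism with $\|\psi^{\pm1}-\id\|_1$ bounded by a constant. Then $\|u\circ\psi\|_\sigma\leq C\|u\|_\sigma$ for $\sigma\leq1$, and for $\sigma\geq1$
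\begin{equation}\label{compo}
\|u\circ\psi\|_\sigma\leq C(\|u\|_\sigma+\|u\|_1\|\psi-\id\|_\sigma),\qquad
\|\psi^{-1}-\id\|_\sigma\leq C\|\psi-\id\|_\sigma .
\end{equation}
Since $hg-\id=(h-\id)\circ g+(g-\id)$, an induction gives
\begin{equation}\label{sum}
\|h_1\cdots h_N-\id\|_r\leq C\sum_i\|h_i-\id\|_r
\end{equation}
whenever the sum is smaller than a fixed constant. Here $C$ does not depend on $N$.

A closed ball for $\|\cdot\|_r$, among maps supported in a fixed compact set, is compact for the $C^0$ topology. On such a ball the $C^0$ and $C^{1+\beta}$ topologies coincide.

\medskip
\noindent\textbf{Potentials.} The map $X\mapsto X^\flat=\iota_X\omega$ identifies vector fields with $(p-1)$-forms, and $X$ is conservative exactly when $X^\flat$ is closed. If $X^\flat=dA$, we call the $(p-2)$-form $A$ a \emph{potential} of $X$. For $p=2$ it is a Hamiltonian function.

We use the Bogovski\u{\i} operator $T$ on compactly supported forms of $\R^m$, defined with a weight supported in $B_{1/2}$. By Costabel and McIntosh \cite{CM}, it has the following properties.
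\begin{itemize}
\item It preserves the forms supported in $\overline B_\varrho$, for every $\varrho\geq1/2$.
\item We have $dT+Td=\id$ in degrees $1,\dots,m-1$, and $dT\gamma=\gamma$ for every $m$-form $\gamma$ of integral zero.
\item It is a pseudodifferential operator of order $-1$. Hence, on forms supported in $\overline B_3$, it is bounded from $C^\sigma$ to $C^{\sigma+1}$ for every non-integer $\sigma>0$.
\end{itemize}
In particular $Td=\id-dT$ is bounded on $(p-1)$-forms of class $C^\sigma$. On a closed manifold, $T$ will denote the operator $d^*\Delta^{-1}$ of Hodge theory. It has order $-1$, and $\gamma-dT\gamma$ is harmonic when $\gamma$ is closed.

\section{Three constructions}\label{three}

\subsection{A chart}

The following chart is of a classical type; compare \cite{Zeh,DM}. For a compactly supported vector field $u$ on $\R^m$, write
$$(\id+u)^*\omega=\omega+du^\flat+Q(Du),$$
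where $Q$ is a polynomial with no terms of degree $0$ or $1$. Given $v$, consider the equation
\begin{equation}\label{chart}
u^\flat+TQ(Du)=v^\flat .
\end{equation}

\begin{lem}\label{lemchart}
There is $\eps_0>0$ with the following property. Let $v$ be supported in $\overline B_\varrho$, where $1/2\leq\varrho\leq2$, and suppose $\|v\|_{1+\beta}\leq\eps_0$. Then \eqref{chart} has a unique solution $u$ supported in $\overline B_\varrho$ with $\|u\|_{1+\beta}\leq2\eps_0$. The diffeomorphism $\Phi(v)=\id+u$ satisfies:
\begin{enumerate}
\item $\Phi(v)^*\omega=\omega+dv^\flat$, and $\Phi$ is a smooth map for the $C^{1+\beta}$ norm;
\item $\|u\|_\sigma\leq2\|v\|_\sigma$ for $\sigma\in\{1+\beta,r,s,s+1\}$;
\item if $v$ is $C^r$, the path $\tau\mapsto\Phi(\tau v)$, $\tau\in[0,1]$, is Lipschitz for the $C^r$ norm;
\item $\Phi$ sends smooth families of smooth vector fields to smooth families of smooth diffeomorphisms.
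\end{enumerate}
Conversely, let $f=\id+u$ be conservative and supported in $\overline B_\varrho$, with $\|u\|_{1+\beta}\leq\eps_0/2$. Define $\Lambda(f)=v$ by \eqref{chart}. Then $\Lambda(f)$ is conservative, $\Phi(\Lambda(f))=f$ and $\|\Lambda(f)\|_r\leq2\|u\|_r$.
\end{lem}

\begin{proof}
For $\|u\|_1\leq1$ and $\sigma$ in the list, \eqref{product} gives
$$\|TQ(Du)\|_\sigma\leq C\|u\|_1\|u\|_\sigma .$$
For small $\eps_0$, the map $u^\flat\mapsto v^\flat-TQ(Du)$ is therefore a contraction of the ball of radius $2\eps_0$ in $C^{1+\beta}$, by \eqref{product} again, and it preserves the bounds in (2). This gives existence, uniqueness and (2). Smooth dependence follows from the implicit function theorem. The form $Q(Du)$ has a compactly supported primitive, so $dTQ(Du)=Q(Du)$. Applying $d$ to \eqref{chart} gives (1), and also the converse statement.

If $u,u'$ are the solutions for $v,v'$, then \eqref{product} gives
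$$\|u-u'\|_r\leq\|v-v'\|_r+C\eps_0\|u-u'\|_r+C(\|u\|_r+\|u'\|_r)\|u-u'\|_1,$$
which proves (3).

Item (4) is the usual bootstrap. A difference quotient $y$ of $u$ satisfies an equation $y^\flat+T(E\cdot Dy)=F$, with $\|E\|_\beta\leq C\eps_0$. The term $F$ is bounded in $C^{1+\beta}$, because the commutator of $T$ with a derivative again has order $-1$. The operator on the left is invertible on $C^{1+\beta}$, so $u$ is $C^{2+\beta}$. The higher derivatives of $u$, in space and in the parameters, satisfy equations with a left side of the same form. We conclude by induction, without decreasing $\eps_0$.
\end{proof}

The lemma also holds on a closed manifold, with $\exp u$ in place of $\id+u$. There $Q$ is a smooth function of $(x,u,Du)$ which vanishes to second order along the zero section. The form it defines is exact, and the proof is unchanged.

\begin{coro}\label{all}
If $M$ is $\D$ or $\Ss^2$, every compactly supported conservative $C^r$ diffeomorphism $f$ belongs to $G^r(M)$.
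\end{coro}

\begin{proof}
This is Zehnder's smoothing argument \cite{Zeh}. Take smooth maps $g_i\to f$, bounded in $C^r$, and set $v_i^\flat=T(g_i^*\omega-\omega)$. For large $i$, the map $f_i=g_i\circ\Phi(v_i)^{-1}$ is a smooth conservative diffeomorphism. It lies in $G^\infty(M)$ by the theorems of Smale and Moser. The maps $ff_i^{-1}$ are bounded in $C^r$ and tend to $\id$. So for large $i$ we have $ff_i^{-1}=\Phi(v)$ with $v$ conservative and $C^r$, and $\Phi(\tau v)$ is a $C^r$ isotopy ending at this map.
\end{proof}

\subsection{Isotopies parametrized by frequency}

Fix a smooth function $\eta$ supported in $B_1$, with integral $1$ and with vanishing moments of orders $1,\dots,k$. Set $\eta_t(x)=t^m\eta(tx)$.

\begin{lem}\label{forward}
Let $w$ be a conservative vector field supported in $\overline B_1$, with $\eps=\|w\|_r$ small enough. The maps $\varphi_t=\Phi(w*\eta_t)$, $t\geq1$, belong to $G^\infty(B_3)$ and converge to $\Phi(w)$ in $C^1$ as $t\to\infty$. The vector field $X_t=\partial_t\varphi_t\circ\varphi_t^{-1}$ has the smooth potential $A_t=T(X_t^\flat)$, which is supported in $\overline B_2$ and satisfies
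\begin{equation}\label{Abound}
\|A_t\|_\sigma\leq C\eps\,t^{\sigma-r-2}\qquad\text{for }\sigma\in\{1+\beta,\,s+1\}.
\end{equation}
\end{lem}

\begin{proof}
The fields $w_t=w*\eta_t$ are smooth and conservative, and they converge to $w$ in $C^{1+\beta}$. By Lemma \ref{lemchart}, only \eqref{Abound} needs proof. The standard smoothing estimates are
$$\|w_t\|_\sigma\leq C\eps\,t^{\sigma-r}\quad(\sigma\geq r),\qquad
\|\dot w_t\|_\sigma\leq C\eps\,t^{\sigma-r-1}\quad(\sigma\geq0).$$
Write $\varphi_t=\id+u_t$. By Cartan's formula, the derivative of $(\id+u)^*\omega$ in a direction $\dot u$ is the exterior derivative of the form
$$\omega\big(\dot u,(I+Du)\,\cdot\,,\dots,(I+Du)\,\cdot\,\big).$$
Hence the derivative of $Q(Du)$ is $d(L(Du)\dot u)$, where $L$ is a polynomial with $L(0)=0$. Differentiating \eqref{chart}, we obtain
$$\dot u_t^\flat+Td\big(L(Du_t)\dot u_t\big)=\dot w_t^\flat .$$
The operator $Td$ is bounded on $C^\beta$ and on $C^s$, and $\|Du_t\|_\beta\leq C\eps$. This gives first $\|\dot u_t\|_\beta\leq C\eps\,t^{\beta-r-1}$. Then, by \eqref{product} and since $1+\beta<r$,
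$$\|\dot u_t\|_s\leq C\|\dot w_t\|_s+C\|u_t\|_{s+1}\|\dot u_t\|_0
\leq C\eps\,t^{s-r-1}(1+t^{1+\beta-r})\leq C\eps\,t^{s-r-1}.$$
By interpolation $\|\dot u_t\|_1\leq C\eps\,t^{-r}$, so $\|\dot u_t\|_1\|u_t\|_s\leq C\eps\,t^{s-r-1}$. Thus \eqref{compo} gives $\|X_t\|_\sigma\leq C\eps\,t^{\sigma-r-1}$ for $\sigma\in\{\beta,s\}$. Applying $T$ proves \eqref{Abound}.
\end{proof}

Conversely, bounds of this type produce a $C^r$ diffeomorphism.

\begin{lem}\label{backward}
Let $t_0\geq1$, $\kappa\leq1$ and $\ell\in\{k+1,k+2\}$. Let $(Y_t)_{t\geq t_0}$ be a continuous family of smooth conservative vector fields, supported in a fixed compact set, with
$$\|Y_t\|_l\leq\kappa\,t^{l-r-1}\qquad(l=1,\dots,\ell).$$
Let $\psi_t$ be its flow, with $\psi_{t_0}=\id$. Then $\psi_t$ converges in $C^1$ to a diffeomorphism $\psi_\infty$, and
$$\|\psi_t-\id\|_l\leq C\kappa\,t^{\max(0,\,l-r)}\quad(l=1,\dots,\ell),\qquad
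\|\psi_t-\id\|_r\leq C\kappa\quad(t_0\leq t\leq\infty).$$
\end{lem}

\begin{proof}
Since $r>1$, we have $\int\|Y_t\|_1\,dt\leq C\kappa$, so $\|\psi_t^{\pm1}-\id\|_1\leq C\kappa$. By \eqref{compo},
$$\|\partial_t\psi_t\|_l\leq C\kappa\,t^{l-r-1}+C\kappa\,t^{-r}\|\psi_t-\id\|_l .$$
Gronwall's lemma gives the first estimate. Substituting it back, we get $\|\partial_t\psi_t\|_l\leq C\kappa\,t^{l-r-1}$ for $l=1$ and $l=k+1$, hence for $l=k$ by interpolation. In particular $\psi_t$ converges in $C^1$. The limit is a compactly supported local diffeomorphism of $\R^m$, hence a diffeomorphism. Finally, if $|x-y|=h\leq1$, then
$$|D^k\psi_t(x)-D^k\psi_t(y)|\leq C\kappa\Big(\int_1^{1/h}h\,\tau^{-\alpha}\,d\tau+\int_{1/h}^\infty\tau^{-1-\alpha}\,d\tau\Big)\leq C\kappa\,h^\alpha ,$$
because $0<\alpha<1$.
\end{proof}

\subsection{Sectors and conjugating maps}

Let $F=\sum_{j\geq0}\Delta_jF$ be a Littlewood--Paley decomposition. The Fourier transform of $\Delta_jF$ is supported in $\{|\xi|\leq2^{j+1}\}$, and $\|\Delta_jF\|_0\leq C2^{-j\sigma}\|F\|_\sigma$. We set
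$$S_l(F)=\sum_{j\geq0}2^{jl}\|\Delta_jF\|_0 .$$
Below, $dx_I$ is a coordinate form of degree $p-2$. It is the constant $1$ when $p=2$.

\begin{lem}\label{sectors}
Let $\lambda\geq2$ and fix $dx_I$. There are at most $C\lambda^m$ pairs $(a_\nu,P_\nu)$ with the following properties.
\begin{enumerate}
\item Each $a_\nu$ is a positive symmetric matrix preserving $\omega$, with $\|a_\nu^{-1}\|=\lambda$ and $a_\nu^*dx_I=\lambda^{2-p}dx_I$.
\item The $P_\nu$ are linear operators from $C_c^\infty(\R^m)$ to $C^\infty(\R^m)$, and $\sum_\nu P_\nu=\id$.
\item For $0\leq l\leq k+3$,
$$\big\|D^l\big((P_\nu F)\circ a_\nu\big)\big\|_0\leq C(\log\lambda)^m\,\lambda^{-l}\,S_l(F).$$
\end{enumerate}
\end{lem}

\begin{proof}
We begin in the plane. For $0<\theta\leq1/4$, we claim that there are at most $C/\theta$ unit vectors $e_\nu$ and even functions $\chi_\nu\in C_c^\infty(\R^2)$ such that
$$\sum_\nu\chi_\nu=1\text{ on the unit disk},\qquad
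\operatorname{supp}\chi_\nu\subset\{|\zeta\cdot e_\nu|\leq C\theta\},\qquad
\|\widehat\chi_\nu\|_{L^1}\leq C\log(1/\theta).$$
Use a radial partition of unity to cut the unit disk into a central disk of radius about $\theta$ and $O(\log(1/\theta))$ dyadic annuli. Cut each annulus by a partition of unity in the direction modulo $\pi$, with steps of size $\theta$. Each resulting piece consists of two bump functions adapted to rectangles. After an affine change of variables these bumps have uniformly bounded supports and derivatives. The $L^1$ norm of the Fourier transform is invariant under such changes, so it is bounded by $C$. Let $\chi_\nu$ be the sum of the pieces with a given direction, and let $e_\nu$ be orthogonal to that direction. Adding the central piece to $\chi_1$ proves the claim.

Suppose that $\omega$ is a volume form. Take $\theta=\lambda^{-m}$ and apply the claim in the plane of the two coordinates missing from $I$. Regard $\chi_\nu$ as a function on $\R^m$. Let $a_\nu$ be multiplication by $\lambda^{m-1}$ on $e_\nu$ and by $\lambda^{-1}$ on $e_\nu^\perp$.

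Suppose that $\omega$ is symplectic, with $m=2n$. Take $\theta=\lambda^{-2}$ and apply the claim in each of the $n$ symplectic coordinate planes. Now $\nu$ is an $n$-tuple of indices, and $\chi_\nu$ is the product of the $n$ corresponding functions. Let $a_\nu$ be multiplication by $\lambda$ on the $n$ chosen unit vectors and by $\lambda^{-1}$ on their orthogonal complement.

In both cases there are at most $C\lambda^m$ indices and (1) holds. Moreover $|a_\nu\xi|\leq C/\lambda$ whenever $|\xi|\leq1$ and $\xi\in\operatorname{supp}\chi_\nu$. Let $P_{\nu,j}$ be the Fourier multiplier with symbol $\chi_\nu(2^{-j-1}\xi)$, and set
$$P_\nu F=\sum_jP_{\nu,j}\Delta_jF .$$
Then (2) holds. The operator $P_{\nu,j}$ is convolution with a measure of total variation at most $C(\log\lambda)^m$. The function $(P_{\nu,j}\Delta_jF)\circ a_\nu$ has its spectrum in the ball of radius $C2^j/\lambda$. By Bernstein's inequality, its derivatives of order $l$ are bounded by $C(\log\lambda)^m(2^j/\lambda)^l\|\Delta_jF\|_0$. Summing over $j$ gives (3).
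\end{proof}

Conjugation by $a_\nu$ distorts supports. We correct this by cutting them into small cubes and rearranging the cubes.

\begin{lem}\label{cubes}
Let $\lambda\geq2$. There are smooth functions $\rho_1,\dots,\rho_J$ supported in $B_3$, with sum $1$ on $\overline B_2$ and with $J\leq C$ independent of $\lambda$, which have the following property. For each $i$ and each matrix $a=a_\nu$ of Lemma \ref{sectors}, there is $b\in G^\infty(\R^m)$ such that
$$Db=a^{-1}\text{ near }\operatorname{supp}\rho_i,\qquad b(\operatorname{supp}\rho_i)\subset B_{1/2}.$$
\end{lem}

\begin{proof}
Let $\delta=1/(100m\lambda)$ and $K=[-3\delta/2,3\delta/2]^m$. Take a partition of unity supported in the cubes $z+[-\delta,\delta]^m$, $z\in\delta\Z^m$. Keep the cubes which meet $\overline B_2$; there are at most $C\delta^{-m}$ of them.

The sets $y+a^{-1}K$, for $y\in a^{-1}(4\delta\Z^m)$, are pairwise disjoint. They lie in the cells of a tiling whose cells have volume $(4\delta)^m$ and diameter less than $1/4$. So at least $c\delta^{-m}$ of them are contained in $B_{1/2}$, where $c>0$ depends only on $m$.

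Divide the retained centers $z$ into $J\leq C$ families, each having at most $c\delta^{-m}$ elements and lying in one class modulo $4\delta\Z^m$. Let $\rho_i$ be the sum of the functions of the $i$-th family. In this family the cubes $z+K$ are disjoint. Assign to them distinct sets $y(z)+a^{-1}K\subset B_{1/2}$. It remains to extend the maps $z+x\mapsto y(z)+a^{-1}x$ to an element of $G^\infty(\R^m)$.

Choose a path from $(z)$ to $(y(z))$ among configurations of distinct points, which is possible since $m\geq2$. First translate the cubes so that their centers are multiplied by a large factor. Next deform each cube about its center by $a^{-\tau}$, $\tau\in[0,1]$. Then move the centers along the chosen path, multiplied by the same factor. Finally bring the factor back to $1$. The bodies stay disjoint in the first and last stages because they are translates of one convex set, and in the other stages because the factor is large. Each body moves by conservative affine maps, and these motions have potentials. Cutting off the potentials near the bodies gives the required isotopy.
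\end{proof}

\section{Reduction of the norm}\label{reduction}

For $R>0$, consider the group
$$\mathcal N_R=G^\infty(B_R)\cdot[G^r(B_R),G^r(B_R)].$$
It is a normal subgroup of $G^r(B_R)$, and the quotient is abelian. Let $\mathcal K(\eps)$ be the set of conservative vector fields $w$ supported in $\overline B_1$ with $\|w\|_r\leq\eps$. It is convex, and compact for the $C^0$ topology.

\begin{prop}\label{key}
For every $c>0$ there are $\eps_1>0$, $R>3$ and a map $\Psi:\mathcal K(\eps_1)\to G^r(B_1)$, continuous for the $C^0$ topologies, such that
$$\Psi(w)\equiv\Phi(w)\pmod{\mathcal N_R},\qquad\|\Psi(w)-\id\|_r\leq c\,\|w\|_r .$$
\end{prop}

\begin{proof}
We will choose $\lambda$ large, then $t_0\geq\lambda$ large, then $\eps_1$ small. None of these choices depends on $w$. Write $\eps=\|w\|_r$, and let $\varphi_t$, $X_t$ and $A_t=\sum_IA_{t,I}\,dx_I$ be given by Lemma \ref{forward}.

\medskip
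\noindent\emph{Step 1: splitting the vector field.} By \eqref{Abound},
$$\|\Delta_jA_{t,I}\|_0\leq C\eps\,t^{-r-2}\min\big((t/2^j)^{1+\beta},(t/2^j)^{s+1}\big).$$
Since $1+\beta<2$ and $s+1>k+3$, summing the geometric series gives
\begin{equation}\label{Sbound}
S_l(A_{t,I})\leq C\eps\,t^{l-r-2}\quad(2\leq l\leq k+3),\qquad
S_0(A_{t,I})+S_1(A_{t,I})\leq C\eps\,t^{\beta-r-1}.
\end{equation}

Consider the triples $\mu=(I,\nu,i)$, where $\nu$ is an index of Lemma \ref{sectors} for $dx_I$ and $i$ is an index of Lemma \ref{cubes}. Number them from $1$ to $N$, so that $N\leq C\lambda^m$. Let $X^\mu_t$ be the vector field with potential
$$\rho_i\cdot(P_\nu A_{t,I})\,dx_I .$$
Since $A_t$ is supported in $\overline B_2$, we have $\sum_\mu X_t^\mu=X_t$. Let $b_\mu$ be the map of Lemma \ref{cubes} for $\rho_i$ and $a_\nu$. Choose $R>3$ such that all the $b_\mu$ belong to $G^\infty(B_R)$.

\medskip
\noindent\emph{Step 2: conjugating the pieces.} The field $Z_t^\mu=(b_\mu)_*X_t^\mu$ is supported in $B_{1/2}$. Near its support, $b_\mu^{-1}$ is locally affine with linear part $a_\nu$. So $Z_t^\mu$ has the potential
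$$\lambda^{2-p}\,\big(\rho_i\cdot P_\nu A_{t,I}\big)\circ b_\mu^{-1}\;dx_I .$$
Let $1\leq l\leq k+2$. To bound $\|Z^\mu_t\|_l$, we differentiate this potential at most $l+1$ times, and use Lemma \ref{sectors} and \eqref{Sbound}. The terms with $l+1$ derivatives on $P_\nu A_{t,I}$ are at most
$$C\lambda^{2-p}(\log\lambda)^m\lambda^{-l-1}\eps\,t^{l-r-1}.$$
All other terms have fewer derivatives on $P_\nu A_{t,I}$, and are at most $C_\lambda t^{\beta-1}\eps\,t^{l-r-1}$. Since $\beta<1$, we can choose $t_0\geq\lambda$ so that, for $t\geq t_0$,
\begin{equation}\label{Zbound}
\|Z_t^\mu\|_l\leq C(\log\lambda)^m\lambda^{1-p-l}\,\eps\,t^{l-r-1}\qquad(1\leq l\leq k+2).
\end{equation}
We also have $\|Z^\mu_t\|_0\leq C_\lambda\eps\,t^{\beta-r-1}$.

\medskip
\noindent\emph{Step 3: factoring the diffeomorphism.} Let $\psi_t^\mu$ be the flow of $X_t^1+\dots+X_t^\mu$, equal to $\id$ at time $t_0$. Set $\psi_t^0=\id$ and
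$$g_t^\mu=(\psi_t^{\mu-1})^{-1}\psi_t^\mu,\qquad h_t^\mu=b_\mu\,g_t^\mu\,b_\mu^{-1}.$$
The $b_\mu$ are finitely many smooth maps depending only on $\lambda$. So, by \eqref{Zbound}, Lemma \ref{backward} applies with $\kappa=C_\lambda\eps$ and $\ell=k+2$ to the flows $\psi^\mu_t$ and to their conjugates by these maps, provided $\eps_1$ is small. In particular, $g_\infty^\mu$ and $h_\infty^\mu$ exist and belong to $G^r(B_R)$. Since $\varphi_t=\psi_t^N\varphi_{t_0}$, we get
$$\Phi(w)=g_\infty^1\cdots g_\infty^N\,\varphi_{t_0}.$$
We define
$$\Psi(w)=h_\infty^1\cdots h_\infty^N .$$
As $\varphi_{t_0}\in G^\infty(B_R)$, we have $\Psi(w)\equiv\Phi(w)$ modulo $\mathcal N_R$.

\medskip
\noindent\emph{Step 4: estimating the factors.} Fix $\mu$ and write $\gamma_t=b_\mu\psi_t^{\mu-1}b_\mu^{-1}$. The isotopy $g_t^\mu$ is generated by $(\psi_t^{\mu-1})^*X_t^\mu$. Hence $h_t^\mu$ is generated by
$$Y_t=\gamma_t^*Z_t^\mu=(D\gamma_t)^{-1}\cdot(Z_t^\mu\circ\gamma_t).$$
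By Lemma \ref{backward},
$$\|\gamma_t-\id\|_l\leq C_\lambda\eps\,t^{\max(0,\,l-r)}\qquad(1\leq l\leq k+2).$$
For small $\eps_1$, the field $Y_t$ is thus supported in $B_{3/4}$, so $h^\mu_\infty\in G^r(B_1)$. For $1\leq l\leq k+1$, estimates \eqref{product} and \eqref{compo} give
$$\|Y_t\|_l\leq C\big(\|Z_t^\mu\|_l+\|Z_t^\mu\|_1\|\gamma_t-\id\|_l+\|Z_t^\mu\|_0\|\gamma_t-\id\|_{l+1}\big).$$
We have $\max(0,l-r)\leq l-1$ and $\max(0,l+1-r)\leq l-\beta$. So the last two terms are at most $C_\lambda\eps^2t^{l-r-1}$. For small $\eps_1$, it follows that $Y_t$ satisfies \eqref{Zbound} for $1\leq l\leq k+1$, with a constant $C$ still independent of $\lambda$.

Now change time by $t=\lambda\tau$, where $\tau\geq t_0/\lambda\geq1$. The generating field becomes $\lambda Y_{\lambda\tau}$, and
$$\|\lambda Y_{\lambda\tau}\|_l\leq C(\log\lambda)^m\lambda^{1-p-r}\,\eps\,\tau^{l-r-1}\qquad(1\leq l\leq k+1).$$
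By Lemma \ref{backward}, $\|h_\infty^\mu-\id\|_r\leq C(\log\lambda)^m\lambda^{1-p-r}\eps$. Since $N\leq C\lambda^m$, estimate \eqref{sum} gives
$$\|\Psi(w)-\id\|_r\leq C(\log\lambda)^m\,\lambda^{m-p+1-r}\,\eps .$$
The exponent of $\lambda$ is negative by \eqref{threshold}. We choose $\lambda$ so that the right side is at most $c\eps$.

\medskip
\noindent\emph{Step 5: continuity.} Suppose that $w_j\to w$ uniformly in $\mathcal K(\eps_1)$. For each $t$, the potentials $A_t$ attached to $w_j$ converge uniformly to the one attached to $w$, by Lemma \ref{lemchart}. They are bounded in $C^{s+1}$, so by interpolation the fields $X_t^\mu$ converge in $C^1$. The $C^1$ norms of these fields are dominated by the integrable function $C_\lambda\eps_1t^{-r}$. By dominated convergence and Gronwall's lemma, the maps $(\psi_\infty^\mu)^{\pm1}$ converge uniformly. Hence $\Psi(w_j)\to\Psi(w)$.
\end{proof}

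\section{Proof of Theorems \ref{disk} and \ref{closed}}\label{proofs}

\subsection{The fixed point argument}

We now apply Mather's principle.

\begin{prop}\label{local}
There is $R>3$ such that $G^r(B_1)\subset G^\infty(B_R)\cdot[G^r(B_R),G^r(B_R)]$.
\end{prop}

\begin{proof}
Let $\eps>0$ be small, and let $f\in G^r(B_1)$ satisfy $\|f-\id\|_r\leq\eps$. By Lemma \ref{lemchart} and \eqref{sum}, there is a constant $C_0\geq1$, independent of $\eps$ and $f$, such that
$$\Lambda(f\circ\Phi(v))\in\mathcal K(C_0\eps)\qquad\text{for all }v\in\mathcal K(\eps).$$
Apply Proposition \ref{key} with $c=1/(2C_0)$, and fix $\eps\leq\eps_1/C_0$. Then
$$v\longmapsto\Lambda\Big(\Psi\big(\Lambda(f\circ\Phi(v))\big)\Big)$$
is a continuous map from $\mathcal K(\eps)$ to itself. By Schauder's theorem it has a fixed point $v$. Modulo $\mathcal N_R$, we obtain
$$\Phi(v)=\Psi\big(\Lambda(f\circ\Phi(v))\big)\equiv f\circ\Phi(v).$$
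Therefore $f\in\mathcal N_R$.

It remains to see that such maps $f$ generate $G^r(B_1)$. A $C^r$ isotopy is continuous in $C^{1+\beta}$. Cutting it into short pieces, we write its endpoint as a product of maps $\Phi(v)$ with $v$ conservative, $C^r$ and compactly supported in $B_1$. By Lemma \ref{lemchart}(3), the map
$$\Phi(\tau'v)\circ\Phi(\tau v)^{-1}-\id=\big(\Phi(\tau'v)-\Phi(\tau v)\big)\circ\Phi(\tau v)^{-1}$$
has $C^r$ norm at most $\eps$ when $|\tau'-\tau|$ is small enough. A second subdivision completes the proof.
\end{proof}

\subsection{Fragmentation and simplicity}

The rest follows the classical pattern of Epstein, Thurston and Banyaga \cite{Ban97}.

\begin{lem}\label{frag}
Let $M$ be a closed manifold or a ball, and let $\mathcal U$ be a cover of $M$ by balls. Then $G^r(M)$ is generated by $G^\infty(M)$ and the groups $G^r(U)$, $U\in\mathcal U$.
\end{lem}

\begin{proof}
Let $f$ be the endpoint of a $C^r$ isotopy with zero flux. Cut the isotopy into short pieces, and replace each piece by the path $\Phi(\tau v)$ with the same endpoint. This does not change the flux. By Lemma \ref{lemchart}, such a path is generated by conservative fields $X_\tau$ which are bounded in $C^r$ and continuous in $C^1$.

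Write $X_\tau^\flat=H_\tau+dA_\tau$, where $A_\tau=T(X_\tau^\flat)$ is bounded in $C^{r+1}$. The form $H_\tau$ is harmonic if $M$ is closed, and zero if $M$ is a ball. Multiply $A_\tau$ by a partition of unity subordinate to $\mathcal U$. This gives a decomposition $X_\tau=X_\tau^0+X^1_\tau+\dots+X_\tau^N$ into conservative fields bounded in $C^r$. Here $(X^0_\tau)^\flat=H_\tau$ is smooth, and $X^i_\tau$ is supported in a fixed compact subset of some $U_i\in\mathcal U$ for $i\geq1$.

On a short time interval, let $\psi^i$ be the flow of $X^0+\dots+X^i$. It is a $C^r$ isotopy. For $i\geq1$, the isotopy $(\psi^{i-1})^{-1}\psi^i$ is supported in $U_i$. Thus $f$ is a product of endpoints of smooth isotopies and of elements of the groups $G^r(U)$. If $M$ is a ball, there are no smooth factors and we are done.

If $M$ is closed, move the smooth factors to the left. Each other factor is replaced by a smooth conjugate, which lies in $G^r(V)$ for some ball $V$. Isotopies supported in balls have zero flux. So the product of the smooth factors also has zero flux, and it lies in $G^\infty(M)$. Finally, apply the case of a ball to each $V$, with a cover refining $\mathcal U$.
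\end{proof}

\begin{proof}[Proof of Theorems \ref{disk} and \ref{closed}]
Let $\Gamma=G^r(M)$ if $M$ is closed, and let $\Gamma=\ker\Cal$ if $M=\D$. In both cases $\Gamma^\infty=\Gamma\cap G^\infty(M)$ is simple, by Theorem \ref{smooth}. Let $N$ be a normal subgroup of $\Gamma$ containing some $f\neq\id$.

Choose a ball $U$ with $f(U)\cap U=\emptyset$. Write $[g,h]=ghg^{-1}h^{-1}$. If $g,h\in\Gamma$ are supported in $U$, then $fg^{-1}f^{-1}$ commutes with $g$ and $h$, so
$$[g,h]=[[g,f],h]\in N .$$
In particular $N\cap\Gamma^\infty$ is nontrivial, and therefore $\Gamma^\infty\subset N$.

Let $U'$ be a ball with compact closure in $U$. Let $N_0$ be the group generated by the conjugates of $[G^r(U'),G^r(U')]$ under $G^\infty(M)$. We claim that $N_0\subset N$. This is clear if $M$ is closed. On the disk, multiply $g,h\in G^r(U')$ by smooth maps supported in two disjoint disks of $U\setminus\overline{U'}$, so as to cancel their Calabi invariants. This does not change $[g,h]$. The Calabi invariant of a conjugating map can be cancelled in the same way, without changing its restriction to $U'$. The claim follows.

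The group $G^\infty(M)$ normalizes $N_0$, so $G^\infty(M)N_0$ is a group. Since $G^\infty(M)$ is transitive, every point is the center of a ball $W$ whose enlargement by the factor $R$ lies in an image of $U'$ under $G^\infty(M)$. By Proposition \ref{local}, $G^r(W)\subset G^\infty(M)N_0$. Lemma \ref{frag} now gives
$$G^r(M)=G^\infty(M)\,N_0 .$$
As $N_0\subset\Gamma$, we conclude that $\Gamma=\Gamma^\infty N_0\subset N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
By the argument above, a nontrivial normal subgroup of $G^r(\D)$ contains a nontrivial commutator. It thus meets $\ker\Cal$ nontrivially, and contains it by Theorem \ref{disk}. This applies in particular to the commutator subgroup, which therefore equals $\ker\Cal$. Since $\Cal(G^\infty(\D))=\R$, a morphism from $G^r(\D)$ to $\R$ is determined by its restriction to $G^\infty(\D)$.
\end{proof}

\section{An example below the threshold}\label{example}

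Give $\Ss^2$ total area $1$ and identify $\D$ with a hemisphere. We use the homogenized link spectral invariants $\mu_d:G^\infty(\Ss^2)\to\R$, $d\geq1$. They have the following properties \cite[Sections 1.2 and 2]{CGHMSS}.
\begin{itemize}
\item Each $\mu_d$ is a homogeneous quasi-morphism of defect at most $2/d$. In particular, it is additive on commuting elements.
\item Each $\mu_d-\mu_{d'}$ extends continuously to the group of homeomorphisms preserving area and orientation.
\item If $\varphi$ is the time-one map of an autonomous Hamiltonian $H$, then $|\mu_d(\varphi)|\leq\max H-\min H$.
\item If moreover $H$ is supported in $\D$ and has finitely many critical values, then
$$\lim_{d\to\infty}d\,\mu_d(\varphi)=\int H\omega-\tfrac12\Ru(\varphi),$$
where $\Ru$ is the Ruelle invariant. When $H$ is a sum of radially decreasing bumps on disjoint disks, $\Ru(\varphi)$ is the sum of their maxima.
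\end{itemize}

\begin{proof}[Proof of Proposition \ref{sharp}]
For $j\geq1$, choose a smooth function $q_j\geq0$ on $[0,1]$ which vanishes near $1$, has negative derivative wherever it is positive, and has derivative $-1$ on $[0,1-2^{-j-3}]$. On a round disk of area $a$, consider the Hamiltonian $a\,q_j(\rho/a)$, where $\rho$ is the area enclosed by the circle through the point. Its time-one map is the identity on the \emph{core} $\{\rho\leq(1-2^{-j-3})a\}$, which makes one full turn. The Lipschitz constants of this map and of its inverse are bounded by a number $L_j\geq1$ independent of $a$.

We choose inductively finite families $\mathcal D_j$ of disjoint round disks in $\D$, of diameter at most $\delta_j$. The disks of $\mathcal D_{j+1}$ lie in the interiors of the cores of $\mathcal D_j$. By Vitali's covering theorem, we can keep the total area of the cores of each family above $1/4$, however small the $\delta_j$ are.

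Let $H_j$ be the sum of the above Hamiltonians over $\mathcal D_j$, and let $\varphi_j$ be its time-one map. The $\varphi_j$ have disjoint supports, and $\Ru(\varphi_j)\geq1/4$. For small $\delta_j$, we thus have $\lim_d d\,\mu_d(\varphi_j)<-1/10$. Once $\mathcal D_1,\dots,\mathcal D_j$ are chosen, take $d_j>d_{j-1}$ such that
$$d_j\sum_{i\leq j}\mu_{d_j}(\varphi_i)\leq-j/10 .$$
Then take $\delta_{j+1}$ so small that $\max H_{j+1}\leq2^{-j-1}/d_j$ and $L_{j+1}\,\delta_{j+1}^{1/(j+1)}\leq2^{-j}$.

Let $\varphi$ be the infinite product of the $\varphi_j$. For $\alpha<1$, interpolation gives $\|\varphi_j^{\pm1}-\id\|_\alpha\leq CL_j\delta_j^{1-\alpha}$, which is summable in $j$. Since $\varphi^{\pm1}-\id=\sum_j(\varphi_j^{\pm1}-\id)$, the map $\varphi$ belongs to the group in the statement.

The series $M_d=\sum_j\mu_d(\varphi_j)$ converges uniformly in $d$. So $M_d\to0$ as $d\to\infty$, while by construction $d_jM_{d_j}\leq1-j/10$. By continuity, $(\mu_d-\mu_{d'})(\varphi)=M_d-M_{d'}$. If $\varphi$ were a product of $N$ commutators, the bound on the defects would give
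$$|M_d-M_{d'}|\leq2N\Big(\frac2d+\frac2{d'}\Big).$$
Letting $d'\to\infty$, we would get $|d\,M_d|\leq4N$ for every $d$, a contradiction.
\end{proof}

\end{document}
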